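\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem,a4wide}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand*{\Cst}{\textup C^*}
\newcommand*{\Cont}{\textup C}
\newcommand*{\red}{\mathrm r}
\newcommand*{\C}{\mathbb C}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\Mat}{\mathbb M}
\newcommand*{\Proj}{\mathbb P}
\newcommand*{\Mult}{\mathcal M}
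\newcommand*{\B}{\mathcal B}
\newcommand*{\E}{\mathcal E}
\newcommand*{\F}{\mathcal F}
\newcommand*{\Hi}{\mathcal H}
\newcommand*{\Id}{\textup{Id}}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\DeclareMathOperator{\Cu}{Cu}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand*{\ip}[2]{\langle #1\mid #2\rangle}

\begin{document}
\title[Cuntz comparison and continuous fields]{Cuntz comparison, continuous fields of Hilbert spaces\\ and weak expectations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cuntz semigroup of every separable \(\Cst\)-algebra order-embeds into the Cuntz semigroup of the Hilbert cube. More precisely, Cuntz comparison in any \(\Cst\)-algebra is equivalent to the existence of non-vanishing sections in certain continuous fields of Hilbert spaces, and every failure of comparison is witnessed by Euler classes. The proof rests on a non-convex separation theorem.

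We deduce that every separable \(\Cst\)-algebra is contained in one with the weak expectation property in such a way that no new Cuntz comparisons appear. In the unital case, all quasitraces extend to the larger algebra. This contains a short, independent proof of the recent negative solution of Kaplansky's quasitrace problem. Finally, we characterise which intermediate \(\Cst\)-algebras of a regular \(\Cst\)-irreducible inclusion are purely infinite, in terms of representations of the underlying Fell bundle.
\end{abstract}
\subjclass[2020]{46L05, 46L08, 46L55}
\maketitle

\section{Introduction}

Much of the theory of inclusions of simple \(\Cst\)-algebras is governed by convexity. Rørdam~\cite{Rordam:Irreducible} showed that a unital inclusion \(A\subseteq B\) is \(\Cst\)-irreducible if and only if every nonzero \(b\in B^+\) satisfies \(\sum_j x_j^*bx_j\ge1\) for finitely many \(x_j\in A\). Since the number of terms is free, this may be tested one state at a time. Similarly, the Galois correspondences of Kennedy--Ursu~\cite{Kennedy-Ursu} and Kwaśniewski--Meyer~\cite{KM} come from Magajna's separation theorem~\cite{Magajna}: if an element lies outside a closed bimodule, then some representation shows this.

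The finer structure of the intermediate algebras depends on the Cuntz relation \(a\precsim b\), which asks for approximations of~\(a\) by a \emph{single} term \(x^*bx\). For instance, \cite[Corollary~4.7]{KM} reduces pure infiniteness of an intermediate algebra~\(C\) of a regular \(\Cst\)-irreducible inclusion \(A\subseteq B\) to the infiniteness in~\(C\) of the nonzero elements of~\(A^+\). This condition is not convex, and individual representations do not detect it. Traces detect only a stabilised form of it.

Beyond traces, the main tool to rule out a comparison is topological. One lets the algebra act on a continuous field of Hilbert spaces and shows, using characteristic classes, that all sections of some subfield have a zero. This idea underlies the examples of Villadsen~\cite{Villadsen}, Rørdam~\cite{Rordam:Finite_infinite} and Toms~\cite{Toms}, the examples of real rank zero by An, Gong and Liu~\cite{AGL}, and OpenAI's non-linear quasitrace \cite{OpenAI, BR:OpenAI}. In each of these cases, the algebra is built from vector bundles so that the method applies.

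In this paper we show that the method is complete. It applies to every \(\Cst\)-algebra and to every comparison that fails. We write \(\Bound(\Hi)\) for the adjointable operators on a Hilbert module~\(\Hi\) and~\(Q\) for the Hilbert cube.

\begin{thmx}[Commutative models for Cuntz comparison]
\label{thmx:model}
Let~\(A\) be a nonzero \(\Cst\)-algebra and let~\(X\) be the space of positive functionals of norm at most~\(1\) on \(A\otimes\Comp\). There are a Hilbert \(\Cont(X)\)-module~\(\Hi\) and a nondegenerate embedding \(A\subseteq\Bound(\Hi)\) with the following property. For \(b\in(A\otimes\Comp)^+\), let~\(\Hi_b\) be the closure of \(b(\Hi\otimes\ell^2)\). For \(a,b\in(A\otimes\Comp)^+\), the following are equivalent:
\begin{enumerate}
\item\label{A1} \(a\precsim b\) in \(A\otimes\Comp\);
\item\label{A2} \(a\precsim b\) in \(\Bound(\Hi)\otimes\Comp\);
\item\label{A3} for each \(\varepsilon>0\), some section of~\(\Hi_b\) vanishes at no \(\varphi\in X\) with \(\varphi(a)\ge\varepsilon\).
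\end{enumerate}
If~\(A\) is separable, then \(X\cong Q\) and these conditions are also equivalent to
\begin{enumerate}[resume]
\item\label{A4} \([\Hi_a]\le[\Hi_b]\) in \(\Cu(\Cont(X))\).
\end{enumerate}
In this case, \([b]\mapsto[\Hi_b]\) is an additive order embedding \(\Cu(A)\hookrightarrow\Cu(\Cont(Q))\), which preserves suprema of increasing sequences.
\end{thmx}

So the Cuntz semigroup of one commutative \(\Cst\)-algebra contains those of all separable \(\Cst\)-algebras, exact or not. When~\ref{A3} fails, the reason is always the Euler class of the universal quotient bundle over a complex projective space (see Proposition~\ref{prop:Euler}).

The algebra \(\Bound(\Hi)\) is the multiplier algebra of a nuclear \(\Cst\)-algebra, and so it has good approximation properties even if~\(A\) has none. This leads to our second main result. Here WEP stands for Lance's weak expectation property, and quasitraces are normalised \(2\)-quasitraces.

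\begin{thmx}[Weak expectations without new comparisons]
\label{thmx:WEP}
Every separable \(\Cst\)-algebra~\(A\) is contained in a separable \(\Cst\)-algebra~\(B\) with the WEP such that \(\Cu(A)\to\Cu(B)\) is an order embedding. If~\(A\) is unital, then the inclusion may be chosen unital. Then every quasitrace on~\(A\) extends to a quasitrace on~\(B\), whereas every tracial state on~\(B\) restricts to an amenable trace on~\(A\).
\end{thmx}

Haagerup~\cite{Haagerup} proved that quasitraces on exact \(\Cst\)-algebras are traces. Kaplansky's question whether this holds in general was answered negatively by OpenAI~\cite{OpenAI}, through a delicate construction of dimension expanding bundle maps; see the account by Blackadar and Rørdam~\cite{BR:OpenAI}. We do not use that result. Theorem~\ref{thmx:WEP} gives a different proof of it and shows that any non-amenable trace leads to a counterexample. We also get simple examples.

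\begin{thmx}[Quasitraces and simple algebras with the WEP]
\label{thmx:quasitraces}
\mbox{}
\begin{enumerate}
\item\label{C1} For every countable non-amenable group~\(G\), the canonical trace on \(\Cst_\red(G)\) extends to a quasitrace on a separable, unital \(\Cst\)-algebra that has the WEP and no tracial state.
\item\label{C2} Every separable, simple, unital, stably finite \(\Cst\)-algebra~\(A\) embeds unitally into a separable, simple \(\Cst\)-algebra with the WEP, real rank zero and stable rank one. If~\(A\) has no amenable trace, then this algebra has no tracial state.
\end{enumerate}
\end{thmx}

We then return to inclusions. By~\cite{KM}, a regular \(\Cst\)-irreducible inclusion has the form \(A\subseteq\Cst_\red(\B)\) for an outer, saturated Fell bundle~\(\B\) over a discrete group~\(G\), and its intermediate \(\Cst\)-algebras are \(\Cst_\red(\B|_H)\) for the subgroups \(H\subseteq G\). The following criterion needs no exactness, separability or unperforation hypothesis.

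\begin{thmx}[Purely infinite intermediate algebras]
\label{thmx:regular}
Let \(A\subseteq\Cst_\red(\B)\) be a regular \(\Cst\)-irreducible inclusion with \(A\ne\C\) and let \(H\subseteq G\) be a subgroup. The following are equivalent:
\begin{enumerate}
\item \(\Cst_\red(\B|_H)\) is purely infinite;
\item for every continuous field~\(\F\) of nonzero representations of \(\Cst_\red(\B|_H)\) over a compact space and every nonzero \(a\in A^+\), the field \(\overline{a\F}\) has a nowhere vanishing section.
\end{enumerate}
\end{thmx}

All of these results come from one observation. Suppose that we may choose an element~\(x\) with \(\varphi(x^*bx)>0\) for each state~\(\varphi\) in a compact convex set, and that the choice depends continuously on~\(\varphi\). Then one~\(x\) works for all these states. The mechanism is Ky Fan's minimax inequality~\cite{Fan}, and it is close in spirit to Lomonosov's use of Schauder's theorem~\cite{Lomonosov}. Fields with infinite-dimensional fibres and no nowhere vanishing section go back to Dixmier and Douady~\cite{DD}; see~\cite{Blanchard-Kirchberg} for an example over the Hilbert cube. The closest use of a fixed-point theorem that we know is in the recent work~\cite{K1} on \(K_1\)-injectivity, which applies Glicksberg's theorem to a map whose values are faces of a state space.

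The paper is organised as follows. Section~\ref{sec:separation} contains the separation theorem and its cohomological form. In Section~\ref{sec:models} we construct~\(\Hi\) and prove Theorem~\ref{thmx:model}. Theorems \ref{thmx:WEP} and~\ref{thmx:quasitraces} are proven in Section~\ref{sec:WEP}. Section~\ref{sec:inclusions} treats \(\Cst\)-irreducible inclusions and contains the proof of Theorem~\ref{thmx:regular}.

\section{A non-convex separation theorem}
\label{sec:separation}

Let~\(Z\) be a compact Hausdorff space. We identify continuous fields of Hilbert spaces over~\(Z\) with Hilbert \(\Cont(Z)\)-modules and call their elements \emph{sections}. A section~\(\zeta\) \emph{vanishes} at~\(z\) if \(\ip{\zeta}{\zeta}(z)=0\). The sections that vanish nowhere on a given closed subset of~\(Z\) form a norm-open set.

For a \(\Cst\)-algebra~\(B\), let \(X(B)\) be the set of positive functionals on~\(B\) of norm at most~\(1\). It is convex and compact in the weak\(^*\) topology.

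\begin{definition}
\label{def:field}
A \emph{positive form} on a complex vector space~\(V\) is a map \(q\colon V\times V\to B\) that is conjugate-linear in the first and linear in the second variable and satisfies \(q(v,v)\ge0\) for all \(v\in V\). The \emph{field of~\(q\)} is the Hausdorff completion \(\E(q)\) of the algebraic tensor product \(V\odot\Cont(X(B))\) for the \(\Cont(X(B))\)-valued inner product
\[
\ip{v\otimes f}{w\otimes g}(\varphi)\defeq\overline{f(\varphi)}\,g(\varphi)\,\varphi(q(v,w)).
\]
\end{definition}

We call the sections in \(V\odot\Cont(X(B))\) \emph{elementary}. An elementary section \(\zeta=\sum_i v_i\otimes f_i\) is the same as a continuous map \(x(\varphi)=\sum_i f_i(\varphi)v_i\) from \(X(B)\) to a finite-dimensional subspace of~\(V\). We have
\begin{equation}
\label{eq:elementary}
\ip{\zeta}{\zeta}(\varphi)=\varphi\bigl(q(x(\varphi),x(\varphi))\bigr),
\end{equation}
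so the inner product is indeed positive.

\begin{theorem}[Separation theorem]
\label{thm:separation}
Let \(q\colon V\times V\to B\) be a positive form and let \(K\subseteq X(B)\) be nonempty, closed and convex. The following are equivalent:
\begin{enumerate}
\item\label{sep1} there is \(v\in V\) with \(\varphi(q(v,v))>0\) for all \(\varphi\in K\);
\item\label{sep2} the field \(\E(q)\) has a section that vanishes nowhere on~\(K\).
\end{enumerate}
\end{theorem}

\begin{proof}
If~\(v\) is as in~\ref{sep1}, then \(v\otimes1\) is as in~\ref{sep2}. Conversely, assume~\ref{sep2}. Since elementary sections are dense, one of them vanishes nowhere on~\(K\). Let~\(x\) be the corresponding map and put
\[
F(\varphi,\psi)\defeq\varphi\bigl(q(x(\psi),x(\psi))\bigr)\qquad\text{for }\varphi,\psi\in K.
\]
This function is continuous, and it is affine in~\(\varphi\). By~\eqref{eq:elementary} and compactness, \(c\defeq\min_{\varphi\in K}F(\varphi,\varphi)\) is strictly positive. We claim that there is \(\psi\in K\) with \(F(\varphi,\psi)\ge c\) for all \(\varphi\in K\). Then \(v\defeq x(\psi)\) satisfies~\ref{sep1}.

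If the claim fails, then the open sets \(U_\varphi\defeq\{\psi\in K: F(\varphi,\psi)<c\}\) for \(\varphi\in K\) cover~\(K\). Choose a finite subcover \(U_{\varphi_1},\dotsc,U_{\varphi_m}\) and a partition of unity \(h_1,\dotsc,h_m\) subordinate to it. The map
\[
(t_1,\dotsc,t_m)\longmapsto\Bigl(h_j\Bigl(\sum_i t_i\varphi_i\Bigr)\Bigr)_{j=1}^m
\]
is a continuous self-map of the standard simplex. Let~\(t\) be a fixed point, which exists by Brouwer's theorem, and let \(\psi\defeq\sum_i t_i\varphi_i\in K\). If \(t_j>0\), then \(h_j(\psi)>0\) and so \(F(\varphi_j,\psi)<c\). Hence
\[
F(\psi,\psi)=\sum_j t_jF(\varphi_j,\psi)<c.
\]
This contradicts the definition of~\(c\).
\end{proof}

\begin{remark}
The claim in this proof is a special case of the inequality in~\cite{Fan}; we included its standard proof. No convexity is needed in the variable~\(\psi\), which is why the theorem applies to single terms \(x^*bx\).
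\end{remark}

The next result gives a second proof and identifies the obstruction. It is not needed later.

\begin{proposition}
\label{prop:Euler}
Assume that condition~\ref{sep1} in Theorem~\ref{thm:separation} fails. Let \(W\subseteq V\) be a subspace of dimension \(n+1<\infty\). There are a compact space~\(Z\), a continuous map \(\kappa\colon Z\to K\), a complex vector bundle~\(E\) over~\(Z\) of rank~\(n\) with nonzero Euler class, and a bundle map \(E\to\kappa^*\E(q)\), such that the pull-back of any section in \(W\odot\Cont(X(B))\) is the image of a section of~\(E\). In particular, all these sections have a zero in~\(K\).
\end{proposition}

\begin{proof}
Let \(\Proj(W)\) be the space of lines in~\(W\) and let
\[
Z\defeq\{(\varphi,\ell)\in K\times\Proj(W):\varphi(q(v,v))=0\text{ for }v\in\ell\}.
\]
This space is compact. Let \(\kappa\colon Z\to K\) and \(p\colon Z\to\Proj(W)\) be the projections. The fibres of~\(p\) are compact and convex, and they are nonempty by assumption. So~\(p\) induces an isomorphism in Čech cohomology by the Vietoris--Begle Theorem \cite[Theorem~6.9.15]{Spanier}. The Euler class of the quotient bundle with fibres \(W/\ell\) generates \(H^{2n}(\Proj(W);\mathbb Z)\cong\mathbb Z\). Hence its pull-back~\(E\) along~\(p\) has nonzero Euler class.

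If \((\varphi,\ell)\in Z\), then the canonical linear map from~\(W\) to the fibre of \(\E(q)\) at~\(\varphi\) kills~\(\ell\). This defines the bundle map. The pull-back of the elementary section given by \(x\colon X(B)\to W\) is the image of the section \((\varphi,\ell)\mapsto x(\varphi)+\ell\) of~\(E\). The latter has a zero because the Euler class of~\(E\) is nonzero.
\end{proof}

\section{Commutative models for Cuntz semigroups}
\label{sec:models}

For \(a,b\in B^+\), we write \(a\precsim b\) if there are \(r_n\in B\) with \(r_n^*br_n\to a\). We use the following facts from \cite[Section~2]{Rordam:UHFII}. We have \(a\precsim a^2\), and \(0\le a\le b\) implies \(a\precsim b\). The relation \(a\precsim b\) holds if and only if \((a-\varepsilon)_+\precsim b\) for all \(\varepsilon>0\). In that case, for each \(\varepsilon>0\) there is \(y\in B\) with \(y^*y=(a-\varepsilon)_+\) and \(yy^*\in\overline{bBb}\). The Cuntz semigroup \(\Cu(B)\) consists of the equivalence classes in \((B\otimes\Comp)^+\).

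By~\cite{CEI}, each countably generated Hilbert \(D\)-module~\(\F\) has a class \([\F]\in\Cu(D)\). Namely, \(\F\) is isomorphic to the closure of \(d\cdot\ell^2(D)\) for some \(d\in(D\otimes\Comp)^+\), and \([\F]=[d]\). This class is additive for direct sums and monotone for inclusions of closed submodules. The class of the closure of an increasing union is the supremum of the classes.

\begin{definition}
Let~\(B\) be a \(\Cst\)-algebra. Its \emph{GNS field}~\(\E_B\) is the field of the form \(q(x,y)=x^*y\) on \(V=B\). We write \(\hat x\defeq x\otimes1\in\E_B\) for \(x\in B\). For \(a\in B^+\) and \(\varepsilon>0\), we put
\[
K_\varepsilon(a)\defeq\{\varphi\in X(B):\varphi(a)\ge\varepsilon\}.
\]
\end{definition}

The fibre of~\(\E_B\) at~\(\varphi\) is the GNS Hilbert space of~\(\varphi\). Left multiplication defines a faithful, nondegenerate representation of~\(B\) by adjointable operators on~\(\E_B\). The set \(K_\varepsilon(a)\) is closed and convex. The section \(\widehat{a^{1/2}}\) belongs to \(\overline{a\E_B}\), and its inner product with itself is the function \(\varphi\mapsto\varphi(a)\).

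\begin{proposition}
\label{prop:section_to_comparison}
Let \(a,b\in B^+\) and \(\varepsilon>0\). If \(\overline{b\E_B}\) has a section that vanishes nowhere on \(K_\varepsilon(a)\), then \((a-\varepsilon)_+\precsim b\) in~\(B\).
\end{proposition}

\begin{proof}
If \(K\defeq K_\varepsilon(a)\) is empty, then \((a-\varepsilon)_+=0\). So let~\(K\) be nonempty. The map \(x\otimes f\mapsto b^{1/2}x\otimes f\) identifies the field of the form \((x,y)\mapsto x^*by\) on~\(B\) with \(\overline{b^{1/2}\E_B}=\overline{b\E_B}\). Hence Theorem~\ref{thm:separation} and compactness give \(x\in B\) and \(\gamma>0\) with \(\varphi(x^*bx)\ge\gamma\) for all \(\varphi\in K\). Put \(\lambda\defeq\norm{a}/\gamma\). We claim that
\begin{equation}
\label{eq:inequality}
a-\varepsilon\cdot1\le\lambda\, x^*bx
\end{equation}
in the unitisation of~\(B\). A state of the unitisation restricts to some \(\varphi\in X(B)\). If \(\varphi\notin K\), then the state is negative on the left hand side. If \(\varphi\in K\), then \(\varphi(a)\le\norm{a}\le\lambda\varphi(x^*bx)\). This proves~\eqref{eq:inequality}. Multiplying it on both sides by \(d\defeq(a-\varepsilon)_+^{1/2}\) gives
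\[
(a-\varepsilon)_+^2\le\lambda\,(xd)^*b(xd).
\]
Thus \((a-\varepsilon)_+\precsim b\).
\end{proof}

In the other direction, comparisons produce sections:

\begin{lemma}
\label{lem:comparison_to_section}
Let~\(\F\) be a Hilbert module and let \(S,T\in\Bound(\F)^+\) satisfy \(S\precsim T\). For each \(\zeta\in\overline{S\F}\) and \(\varepsilon>0\), there is \(\zeta'\in\overline{T\F}\) with \(\norm{\ip{\zeta'}{\zeta'}-\ip{\zeta}{\zeta}}<\varepsilon\).
\end{lemma}

\begin{proof}
By density, we may assume that \(\zeta=S^{1/2}\theta\) with \(\theta\in\F\). Choose \(r\in\Bound(\F)\) with \(\norm{r^*Tr-S}\,\norm{\theta}^2<\varepsilon\) and put \(\zeta'\defeq T^{1/2}r\theta\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:model}]
Let \(B\defeq A\otimes\Comp\), so that \(X=X(B)\). The representation of~\(B\) on~\(\E_B\) extends to \(\Mult(B)\). Let \(\Hi\defeq(1\otimes e_{11})\E_B\). The matrix units \(1\otimes e_{ij}\) give an isomorphism \(\E_B\cong\Hi\otimes\ell^2\), under which the representation of~\(B\) is the amplification of a faithful, nondegenerate representation of~\(A\) on~\(\Hi\). Thus \(\Hi_b=\overline{b\E_B}\).

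Clearly, \ref{A1} implies~\ref{A2}. Assume~\ref{A2}. Then \(a\precsim b\) in \(\Bound(\E_B)\). Lemma~\ref{lem:comparison_to_section} for \(\zeta=\widehat{a^{1/2}}\) gives \(\zeta'\in\Hi_b\) with
\begin{equation}
\label{eq:lower}
\ip{\zeta'}{\zeta'}(\varphi)>\varphi(a)-\varepsilon\qquad\text{for all }\varphi\in X.
\end{equation}
This implies~\ref{A3}. And~\ref{A3} implies~\ref{A1} by Proposition~\ref{prop:section_to_comparison}.

Now let~\(A\) be separable. Then~\(X\) is infinite-dimensional and embeds affinely into a separable Hilbert space as a compact convex set. So \(X\cong Q\) by Keller's theorem~\cite{Keller}. The modules \(\Hi\) and~\(\Hi_b\) are countably generated. Since~\(\Hi_a\) is the closure of the increasing union of the submodules \(\Hi_{(a-1/n)_+}\),
\begin{equation}
\label{eq:sup}
[\Hi_a]=\sup_n\,[\Hi_{(a-1/n)_+}].
\end{equation}
Assume~\ref{A1} and choose \(y\in B\) with \(y^*y=(a-1/n)_+\) and \(yy^*\in\overline{bBb}\). The map \((y^*y)^{1/2}\zeta\mapsto y\zeta\) identifies \(\Hi_{(a-1/n)_+}\) with \(\overline{y\E_B}\subseteq\Hi_b\). So~\eqref{eq:sup} gives~\ref{A4}.

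Conversely, assume~\ref{A4}. Then \(\Hi_a\) and~\(\Hi_b\) are isomorphic to the closed ranges of two positive operators \(S\precsim T\) on \(\ell^2(\Cont(X))\). Lemma~\ref{lem:comparison_to_section} again gives \(\zeta'\in\Hi_b\) with~\eqref{eq:lower}. So~\ref{A3} holds.

It follows that \([b]\mapsto[\Hi_b]\) is a well-defined order embedding. It is additive because \(\Hi_{a+b}=\Hi_a\oplus\Hi_b\) if \(ab=0\). If \([a]\) is the supremum of an increasing sequence \(([a_k])_k\), then each \((a-1/n)_+\) is Cuntz below some~\(a_k\). So \([\Hi_a]=\sup_k[\Hi_{a_k}]\) by~\eqref{eq:sup}.
\end{proof}

Rørdam's construction in~\cite{Rordam:Finite_infinite} starts from the stable multiplier algebra of an infinite product of spheres. Its analogue for the Hilbert cube is universal:

\begin{corollary}
Every separable \(\Cst\)-algebra embeds into \(\Mult(\Cont(Q)\otimes\Comp)\) by a \(^*\)-homomorphism that induces an order embedding of Cuntz semigroups.
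\end{corollary}

\begin{proof}
Kasparov's Stabilisation Theorem identifies \(\Bound(\Hi)\) with a corner in \(\Mult(\Cont(Q)\otimes\Comp)\). Elements of a corner are Cuntz comparable in the corner if and only if they are so in the whole algebra.
\end{proof}

\begin{remark}
The base space must be infinite-dimensional. If~\(A\) is simple and not elementary and \(b\ne0\) is positive, then~\(b\) has infinite rank in every nonzero representation. Over a finite-dimensional compact space, all separable fields with infinite-dimensional fibres are trivial~\cite{DD}, and so they cannot distinguish such elements. We also note that the embedding into \(\Cu(\Cont(Q))\) need not preserve compact containment: a projection may go to a field of infinite rank.
\end{remark}

\section{Weak expectations and quasitraces}
\label{sec:WEP}

A \(\Cst\)-algebra~\(B\), acting on the Hilbert space~\(H\) of its universal representation, has the \emph{WEP} if there is a unital completely positive map \(\Phi\colon\Bound(H)\to B^{**}\) that is the identity on~\(B\). Injective \(\Cst\)-algebras have the WEP. Let~\(R\) be the full \(\Cst\)-algebra of the free group on countably many generators. By a theorem of Kirchberg~\cite{Kirchberg}, \(B\) has the WEP if and only if the minimal and maximal \(\Cst\)-norms on \(B\odot R\) coincide; see also \cite[Section~13.2]{Brown-Ozawa}. The following lemma uses standard techniques and is probably known.

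\begin{lemma}
\label{lem:multiplier_WEP}
If~\(D\) is \(\sigma\)-unital and nuclear, then \(\Mult(D)\) has the WEP.
\end{lemma}

\begin{proof}
Let~\(F\) be a finite set of contractions in \(\Mult(D)\) and let \(\varepsilon>0\). Using a quasi-central approximate unit as in~\cite{Arveson}, we find \(f_n\in D^+\) for \(n\ge1\) such that \(\sum_n f_n^2=1\) strictly and \(\norm{f_nx-xf_n}<2^{-n}\varepsilon\) for \(x\in F\). Then \(\norm{x-\sum_n f_nxf_n}\le\varepsilon\) for \(x\in F\). Choose positive contractions \(g_n\in D\) with \(\norm{g_nf_n-f_n}<2^{-n}\varepsilon\). Since~\(D\) is nuclear, there are completely positive contractions \(\sigma_n\colon D\to\Mat_{k_n}\) and \(\rho_n\colon\Mat_{k_n}\to D\) with
\[
\norm{\rho_n\sigma_n(g_nxg_n)-g_nxg_n}<2^{-n}\varepsilon\qquad\text{for }x\in F.
\]
Let \(P\defeq\prod_n\Mat_{k_n}\) and define completely positive contractions \(\sigma\colon\Mult(D)\to P\) and \(\rho\colon P\to\Mult(D)\) by
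\[
\sigma(x)\defeq\bigl(\sigma_n(g_nxg_n)\bigr)_n,\qquad
\rho\bigl((y_n)_n\bigr)\defeq\sum_n f_n\rho_n(y_n)f_n;
\]
the sum converges strictly. For \(x\in F\), the \(n\)th summand of \(\rho\sigma(x)\) differs from \(f_nxf_n\) by at most \(3\cdot2^{-n}\varepsilon\). Hence \(\norm{\rho\sigma(x)-x}\le4\varepsilon\).

Completely positive contractions induce contractions on minimal and maximal tensor products, and~\(P\) is injective. So any \(t\in\Mult(D)\odot R\) satisfies
\[
\norm{(\rho\sigma\otimes\Id)(t)}_{\max}\le\norm{(\sigma\otimes\Id)(t)}_{\max}=\norm{(\sigma\otimes\Id)(t)}_{\min}\le\norm{t}_{\min}.
\]
Since \(F\) and~\(\varepsilon\) were arbitrary, \(\norm{t}_{\max}\le\norm{t}_{\min}\).
\end{proof}

For a unital \(\Cst\)-algebra~\(A\), let \(W(A)\subseteq\Cu(A)\) be the subsemigroup given by matrices over~\(A\). A \emph{dimension function} is an additive, order-preserving map \(d\colon W(A)\to[0,\infty)\) with \(d[1]=1\). By \cite[Theorem~II.2.2]{BH}, the formula \(d_\tau[a]=\lim_n\tau(a^{1/n})\) defines a bijection between quasitraces and lower semicontinuous dimension functions.

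\begin{lemma}
\label{lem:extension}
Let \(A\subseteq B\) be a unital inclusion such that \(\Cu(A)\to\Cu(B)\) is an order embedding. Then every quasitrace on~\(A\) extends to a quasitrace on~\(B\).
\end{lemma}

\begin{proof}
Let~\(\tau\) be a quasitrace on~\(A\). By assumption, \(W(A)\) is a subsemigroup of \(W(B)\) with the relative order, and it contains the order unit~\([1]\). States on such a subsemigroup extend to the whole semigroup by \cite[Corollary~2.7]{BR:States}. So~\(d_\tau\) extends to a dimension function~\(d\) on~\(B\). Then \(\bar d[b]\defeq\sup_{\varepsilon>0}d[(b-\varepsilon)_+]\) is a lower semicontinuous dimension function on~\(B\) by \cite[Proposition~4.1]{Rordam:UHFII}. It still extends~\(d_\tau\) because~\(d_\tau\) is lower semicontinuous. The quasitrace that corresponds to~\(\bar d\) extends~\(\tau\).
\end{proof}

A tracial state on a unital subalgebra \(A\subseteq\Bound(H)\) is \emph{amenable} if it extends to a state on \(\Bound(H)\) that is invariant under conjugation by the unitaries in~\(A\). This does not depend on the faithful representation. The algebra \(\Cst_\red(G)\) has an amenable trace if and only if~\(G\) is amenable; see \cite[Sections 6.2 and~6.3]{Brown-Ozawa}.

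\begin{lemma}
\label{lem:amenable}
Let \(A\subseteq B\) be a unital inclusion and let~\(B\) have the WEP. Then every tracial state on~\(B\) restricts to an amenable trace on~\(A\).
\end{lemma}

\begin{proof}
A tracial state on~\(B\) extends to a normal tracial state~\(T\) on~\(B^{**}\). A weak expectation \(\Phi\colon\Bound(H)\to B^{**}\) is a \(B\)-bimodule map. So \(T\circ\Phi\) is invariant under conjugation by the unitaries in~\(A\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:WEP}]
We may assume \(A\neq0\). Let~\(\Hi\) be as in Theorem~\ref{thmx:model} and let \(M\defeq\Bound(\Hi)\). The inclusion \(A\subseteq M\) is unital if~\(A\) is. The algebra \(\Comp(\Hi)\) is \(\sigma\)-unital and nuclear because it is a corner in \(\Cont(X)\otimes\Comp\). So its multiplier algebra~\(M\) has the WEP by Lemma~\ref{lem:multiplier_WEP}.

The maximal norm of an element of \(M\odot R\) is the infimum of its maximal norms in \(C\odot R\) over the separable subalgebras \(C\subseteq M\) that contain its coefficients. A countable iteration therefore gives a separable, unital subalgebra \(B\subseteq M\) containing~\(A\) such that the maximal norms on \(B\odot R\) and \(M\odot R\) agree. Then~\(B\) has the WEP.

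The composite map \(\Cu(A)\to\Cu(B)\to\Cu(M)\) is an order embedding by Theorem~\ref{thmx:model}. Hence so is \(\Cu(A)\to\Cu(B)\). The remaining claims follow from Lemmas \ref{lem:extension} and~\ref{lem:amenable}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:quasitraces}]
Statement~\ref{C1} is Theorem~\ref{thmx:WEP} for \(A=\Cst_\red(G)\).

For~\ref{C2}, we use two results of Blackadar and Handelman~\cite{BH}: a unital, stably finite \(\Cst\)-algebra has a quasitrace, and a unital \(\Cst\)-algebra with a quasitrace admits a unital \(^*\)-homomorphism to a nonzero finite \(\textup{AW}^*\)-algebra. Put \(A_0\defeq A\) and assume that a separable, simple, unital, stably finite algebra~\(A_n\) is given. Theorem~\ref{thmx:WEP} provides a unital inclusion \(A_n\subseteq B_n\) into a separable algebra with the WEP and a quasitrace. Map~\(B_n\) unitally to a finite \(\textup{AW}^*\)-algebra and then to a simple quotient~\(N\) of it. Finite \(\textup{AW}^*\)-algebras have real rank zero and stable rank one, and hence so does~\(N\). These two properties and simplicity are separably inheritable \cite[Section~II.8.5]{Blackadar}. So the image of~\(B_n\) lies in a separable, simple subalgebra \(A_{n+1}\subseteq N\) of real rank zero and stable rank one. In particular, \(A_{n+1}\) is stably finite.

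The unital maps \(A_n\to B_n\to A_{n+1}\) are injective on~\(A_n\) because~\(A_n\) is simple. Their inductive limit~\(C\) is separable and simple and has real rank zero and stable rank one. For \(t\in A_n\odot R\), we have
\[
\norm{t}_{C\otimes_{\max}R}\le\norm{t}_{B_n\otimes_{\max}R}=\norm{t}_{B_n\otimes_{\min}R}=\norm{t}_{A_n\otimes_{\min}R}=\norm{t}_{C\otimes_{\min}R}.
\]
By density, \(C\) has the WEP. The last claim follows from Lemma~\ref{lem:amenable}.
\end{proof}

\begin{remark}
The WEP in Theorem~\ref{thmx:WEP} cannot be improved to nuclearity, even if~\(A\) is exact. Indeed, if~\(G\) is a non-abelian free group and \(A=\Cst_\red(G)\), then any~\(B\) as in the theorem has a quasitrace and no trace. So~\(B\) is not exact by~\cite{Haagerup}.
\end{remark}

\section{Pure infiniteness for \(\Cst\)-irreducible inclusions}
\label{sec:inclusions}

We first compare the convex and the non-convex conditions for a general inclusion. For a unital inclusion \(A\subseteq B\) and \(b\in B^+\), let \(\F_A(b)\) be the field of the form \((x,y)\mapsto x^*by\) on \(V=A\), restricted to the state space of~\(B\). Its fibre at~\(\varphi\) is the closure of \(b^{1/2}A\xi_\varphi\), where~\(\xi_\varphi\) is the cyclic vector in the GNS representation.

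\begin{proposition}
Let \(A\subseteq B\) be a unital inclusion.
\begin{enumerate}
\item\label{rel1} Let \(b\in B^+\) and \(n\ge1\). There are \(x_1,\dotsc,x_n\in A\) with \(\sum_j x_j^*bx_j\ge1\) if and only if \(\F_A(b)^{\oplus n}\) has a nowhere vanishing section.
\item\label{rel2} The inclusion is \(\Cst\)-irreducible if and only if all fibres of \(\F_A(b)\) are nonzero for all nonzero \(b\in B^+\).
\end{enumerate}
\end{proposition}

\begin{proof}
A positive element of~\(B\) is invertible if and only if all states are strictly positive on it. So~\ref{rel1} is Theorem~\ref{thm:separation} for the form \((x,y)\mapsto\sum_j x_j^*by_j\) on~\(A^n\), where~\(K\) is the state space of~\(B\). By compactness, all fibres of \(\F_A(b)\) are nonzero if and only if \(\F_A(b)^{\oplus n}\) has a nowhere vanishing section for some~\(n\). Now~\ref{rel2} follows from~\ref{rel1} and Rørdam's criterion \cite[Proposition~3.7]{Rordam:Irreducible}, which we recalled in the introduction.
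\end{proof}

\begin{definition}
A \emph{continuous field of nonzero representations} of a \(\Cst\)-algebra~\(C\) over a compact Hausdorff space~\(Z\) is a Hilbert \(\Cont(Z)\)-module~\(\F\) whose fibres are all nonzero, together with a nondegenerate \(^*\)-homomorphism \(C\to\Bound(\F)\).
\end{definition}

Recall that a simple \(\Cst\)-algebra \(C\ne\C\) is purely infinite if and only if \(a\precsim b\) for all nonzero \(a,b\in C^+\). Then the same holds in all matrix algebras over~\(C\).

\begin{proposition}
\label{prop:purely_infinite}
A simple \(\Cst\)-algebra \(C\ne\C\) is purely infinite if and only if \(\overline{b\F}\) has a nowhere vanishing section for every continuous field~\(\F\) of nonzero representations of~\(C\) and every nonzero \(b\in C^+\).
\end{proposition}

\begin{proof}
Let~\(C\) be purely infinite and let \(\F\) and~\(b\) be as in the statement. By compactness and nondegeneracy, there are \(\zeta_1,\dotsc,\zeta_n\in\F\) and \(a\in C^+\) with \(\sum_i\ip{\zeta_i}{a\zeta_i}\ge1\). We have \(a\otimes1_n\precsim b\otimes e_{11}\) in \(\Mat_n(C)\). Lemma~\ref{lem:comparison_to_section} for the section \((a^{1/2}\zeta_i)_i\) of~\(\F^n\) and \(\varepsilon=1\) gives a nowhere vanishing section of \(\overline{b\F}\).

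For the converse, let \(a,b\in C^+\) be nonzero and let \(0<\varepsilon<\norm{a}\). The restriction~\(\F\) of~\(\E_C\) to \(K_\varepsilon(a)\) is a continuous field of nonzero representations because \(\widehat{a^{1/2}}\) has no zero there. So \(\overline{b\F}\) has a nowhere vanishing section. Restrictions of sections of \(\overline{b\E_C}\) are dense in \(\overline{b\F}\). Hence one of them vanishes nowhere on \(K_\varepsilon(a)\), and Proposition~\ref{prop:section_to_comparison} gives \((a-\varepsilon)_+\precsim b\). Thus \(a\precsim b\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:regular}]
The algebra \(C\defeq\Cst_\red(\B|_H)\) is simple and different from~\(\C\). By the main theorem of~\cite{KM}, \(A\) supports~\(C\). That is, for each nonzero \(b\in C^+\) there is a nonzero \(a\in A^+\) with \(a\precsim b\) in~\(C\). If \(\overline{a\F}\) has a nowhere vanishing section, then so does \(\overline{b\F}\) by Lemma~\ref{lem:comparison_to_section}. Hence it suffices to test the condition in Proposition~\ref{prop:purely_infinite} on elements of~\(A\).
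\end{proof}

If~\(H\) is amenable, then the full and reduced section algebras of~\(\B|_H\) coincide. Then the fields in Theorem~\ref{thmx:regular} are just the nondegenerate representations of the Fell bundle~\(\B|_H\) on Hilbert \(\Cont(Z)\)-modules with nonzero fibres. For a crossed product, they are the continuous families of covariant representations.

We end with an analogue of Tarski's alternative. Real-valued invariant measures only decide whether some multiple of a set is paradoxical. If we allow measures with values in \(\Cu(\Cont(Q))\), then no multiples are needed. A saturated Fell bundle \(\B=(B_g)_{g\in G}\) acts on the Cuntz semigroup of its unit fibre~\(A\) by \([\E]\mapsto[\E\otimes_AB_g]\).

\begin{corollary}
Let~\(\B\) be a saturated Fell bundle over a discrete group~\(G\) with unit fibre~\(A\), and let \(B\defeq\Cst_\red(\B)\) be separable. There is a \(G\)-invariant, additive, order-preserving map \(\mu\colon\Cu(A)\to\Cu(\Cont(Q))\) such that
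\[
a\precsim b\text{ in }B\otimes\Comp\quad\Longleftrightarrow\quad\mu[a]\le\mu[b]
\]
for all \(a,b\in(A\otimes\Comp)^+\). In particular, a nonzero \(a\in A^+\) is properly infinite in~\(B\) if and only if \(2\mu[a]\le\mu[a]\).
\end{corollary}

\begin{proof}
Compose the map \(\Cu(A)\to\Cu(B)\), \([\E]\mapsto[\E\otimes_AB]\), with the embedding in Theorem~\ref{thmx:model} for~\(B\). Since~\(\B\) is saturated, multiplication gives isomorphisms \(B_g\otimes_AB\cong B\) of \(A\)-\(B\)-correspondences. So the composite map is \(G\)-invariant.
\end{proof}

\end{document}
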